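\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newcommand{\defstyle}[1]{\textbf{#1}}
\newcommand{\bs}[1]{\boldsymbol{#1}}
\newcommand{\At}{\tilde A_2}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\lk}{\operatorname{lk}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Complexes with Projective Plane Links Have Subfactorial Growth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, for fixed $q$, there are only $v^{o(v)}$ connected triangle complexes with at most $v$ vertices in which every vertex link is the incidence graph of a projective plane of order $q$. These are the finite quotients of $\At$-buildings, including the exotic ones, for which no classification is available. The bound persists when $o(v)$ vertices are allowed to have other links of bounded size. So these complexes, unlike regular graphs, admit no random model with entropy of order $v\log v$, even an approximate one. The proof covers a complex by large balls with sparse random centers, and uses the cover to encode the complex with few long-range edges. No assumption on the girth is made. Short loops are controlled by an elementary argument with two explicit martingales along straight lines of the building.
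\end{abstract}

\section{Introduction}

\subsection{Counting Complexes with Prescribed Links}

How many finite spaces have a given local structure? For complexes of bounded degree with $v$ vertices, there are at most $v^{Cv}$, since it is enough to list the cells around each vertex. This order of growth is attained in the familiar settings of rank one. There are $v^{(d/2-1+o(1))v}$ unlabeled $d$-regular graphs for fixed $d\geq 3$~\cite{Bo82}, and $v^{\Theta(v)}$ hyperbolic manifolds of a given dimension $n\geq 4$ and volume at most $v$~\cite{BGLM02}. For graphs, this abundance comes with the configuration model, in which the edges are created by a uniformly random matching.

In dimension two, a basic local structure is the following. Call a vertex of a triangle complex \defstyle{projective} (of order $q$) if its link is the incidence graph of a projective plane of order $q\geq 2$. The plane need not be Desarguesian and may depend on the vertex. An \defstyle{$\At$-complex} of order $q$ is a connected triangle complex all of whose vertices are projective. The finite ones are exactly the compact quotients of $\At$-buildings by groups acting freely. They include the two-dimensional Ramanujan complexes~\cite{LSV05}, which are standard examples of high dimensional expanders.

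Finding random models of bounded degree high dimensional expanders is a well known problem; see the survey~\cite{Lu18}. We study the counting question behind it for this local structure: Does the number of $\At$-complexes grow like $v^{\Theta(v)}$? Higher rank alone does not decide the answer. For instance, products of regular graphs with one fixed regular graph give $v^{\Theta(v)}$ square complexes with complete bipartite links. For simple Lie groups of higher rank there are far fewer lattices, but the known counts use arithmeticity~\cite{BL12}. This tool is not available here. There are uncountably many $\At$-buildings of a given order~\cite{Ro86}, some of the exotic (i.e., non-algebraic) ones have lattices~\cite{CMSZ93,Ra17}, and these lattices are not linear~\cite{BCL19}. As far as we know, nothing better than $v^{O(v)}$ was known.

Let $a_q(v)$ be the number of isomorphism classes of $\At$-complexes of order $q$ with at most $v$ vertices. We answer the above question in the negative:

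\begin{theorem}
\label{thm:main}
For every $q\geq 2$, one has $a_q(v)=v^{o(v)}$ as $v\to\infty$.
\end{theorem}

The theorem is deduced in Section~\ref{sec:proof} from a version that tolerates defects (Theorem~\ref{thm:defects}). The next subsection explains the argument informally and states this version.

\subsection{Ideas, Sketch of the Proof, and Further Results}

\subsubsection{Motivation: The length of a description}

A tree with $v$ vertices can be described with $O(v)$ bits, while each additional edge takes $O(\log v)$ bits. Suppose that a complex $Y$ has, on the same vertex set, a graph $H$ of bounded degree with $(1+\alpha)v$ edges, such that neighbors in $Y$ are at bounded distance in $H$. Then $H$ is described with $O(v)+O(\alpha v\log v)$ bits, and $Y$ is recovered from $H$ with $O(v)$ further bits. The constant in $O(v)$ may depend on $\alpha$ in any way. So the goal is to find such an $H$ for arbitrarily small $\alpha$.

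\subsubsection{A cover by random balls}

A ball of radius $R$ in an $\At$-building has $b_R\asymp Rq^{2R}$ vertices. The polynomial factor, which is absent in a tree, gives $b_{2R+1}/b_R^2\to 0$. Declare each vertex a center with probability $t/b_R$. If the balls of $Y$ are as large as those of the building, then all but a fraction $e^{-t}$ of the vertices are within distance $R$ of a center. On the other hand, the number of pairs of centers within distance $2R+1$ is about $t^2vb_{2R+1}/b_R^2$, which is a small multiple of $v$. The graph $H$ joins each vertex to a center and joins nearby centers to each other.

\subsubsection{Removing the condition on short loops}

The last construction needs that few vertices of $Y$ lie on short noncontractible loops. This is not among our assumptions, and it fails for the square complexes mentioned above. We prove that it is automatic for $\At$-complexes, by showing that every infinite local limit $\bs Y$ of them is simply connected (Theorem~\ref{thm:limit}).

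By a spectral gap and an entropy argument, $\bs Y$ has nonconstant bounded harmonic functions with positive probability. Lift such a function $u$ to the building, and follow a random straight line that comes from a point $p$ at infinity. By martingale convergence, a certain local expression $M$ in $u$ becomes almost constant along the edges that point away from $p$. If $\bs Y$ is not simply connected, the line passes infinitely often through places where a deck transformation $\gamma$ has bounded displacement and moves the direction of $p$. There, $M$ is also almost constant along the edges that point away from $\gamma p$. The two directions are distinct points of a projective plane, so only one line contains both. We use this to show that $M$ agrees on parallel lines, and a short computation then forces $u$ to be constant.

\subsubsection{Defects and subgroup growth}

Since the argument goes through local limits, it is not affected by a small proportion of bad vertices.

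\begin{theorem}
\label{thm:defects}
For all $q\geq 2$, $D\geq 2$ and $\epsilon>0$, there are $\delta>0$ and $v_0$ such that the following holds for $v\geq v_0$. Up to isomorphism, at most $v^{\epsilon v}$ connected triangle complexes have $v$ vertices, degree at most $D$, and at most $\delta v$ vertices that are not projective of order $q$.
\end{theorem}

In particular, if a random connected complex of bounded degree has $v$ vertices, all but $o(v)$ of them projective, then its isomorphism class has Shannon entropy $o(v\log v)$. We also obtain:

\begin{corollary}
\label{cor:subgroups}
A group that acts freely and cocompactly on a locally finite thick $\At$-building has at most $n^{o(n)}$ subgroups of index $n$.
\end{corollary}

We do not determine the true order of $a_q(v)$, and our treatment of short loops uses the geometry of projective planes. So we leave the following open.

\begin{problem}
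Is $a_q(v)\leq C^v$ for some $C=C(q)$? Does Theorem~\ref{thm:main} hold for quotients of buildings of types $\tilde C_2$ and $\tilde G_2$?
\end{problem}

\subsection{Related Works}

Sparse random centers were used by Fr\k{a}czyk, Mellick and Wilkens~\cite{FMW} to prove fixed price one and sublinear rank for lattices in higher rank Lie groups. Covers by large overlapping balls with Bernoulli centers were used by Khezeli~\cite{Kh25} for products of groups; see also Bevilacqua and Bowen~\cite{BB25}. Slutsky~\cite{Sl26a} reduced the method to a count of pairs of centers and applied it to affine buildings. In~\cite{Sl26b}, he bounded the rank and the torsion in first homology for quotients of a fixed building, assuming that they Benjamini--Schramm converge to it.

For quotients of algebraic spaces, such convergence is proved in~\cite{ABB17} and~\cite{GL18}, by means of the Stuck--Zimmer theorem~\cite{SZ94} and its non-Archimedean analogue. For lattices on arbitrary $\At$-buildings, Bader, Furman and L\'ecureux~\cite{BFL23} proved the normal subgroup theorem.

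The present paper relates to these works as follows:
\begin{itemize}
\item The graph $H$ is the cover by balls of~\cite{Kh25}, in the form and with the edge count given in~\cite{Sl26a}. It is a rewiring in the sense of Elek's combinatorial cost~\cite{El07}. We use it to count spaces instead of generators.
\item In a counting problem the building is not fixed, and no convergence can be assumed. With defects, the complexes are not even quotients of buildings. So the convergence theorems above do not apply.
\item Flowing in a singular direction to simplify a boundary function goes back to Margulis's factor theorem~\cite{Ma91}, and it is also used in~\cite{BFL23}. Our version works with local identities and needs no factor theorem. The spectral gap is Garland's method~\cite{Ga73} in the form of~\cite{Op18}, and the entropy argument is that of~\cite{KV83,BC12}. We include both proofs.
\end{itemize}

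\subsection{The Structure of the Paper}

Section~\ref{sec:def} collects the facts on buildings and local limits that we need. Section~\ref{sec:harmonic} studies bounded harmonic functions on a single complex. Section~\ref{sec:limit} applies this to unimodular random complexes. The counting results are proved in Section~\ref{sec:proof}.

\section{Definitions and Notation}
\label{sec:def}

\subsection{Notation}

We fix $q\geq 2$ and put $N:=q^2+q+1$. Random complexes and their roots are written in boldface.

A \defstyle{triangle complex} is a CW complex of dimension at most two whose 2-cells are attached along closed edge paths of length three. Loops and multiple edges are allowed. The \defstyle{link} $\lk(y)$ of a vertex $y$ is the graph whose vertices are the edge-ends at $y$ and whose edges are the corners of triangles at $y$. The complex has \defstyle{degree at most $D$} if every link has at most $D$ vertices and at most $D$ edges. An $\At$-complex has degree at most $(q+1)N$. The set of vertices within graph distance $R$ of $y$ is denoted by $B(y,R)$.

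On an $\At$-complex, $P$ is the operator of the simple random walk, which leaves a vertex through one of its $2N$ edge-ends, chosen uniformly. A function $u$ on the vertices is \defstyle{harmonic} if $Pu=u$. The complex is \defstyle{Liouville} if all of its bounded harmonic functions are constant.

If $A$ and $B$ are commuting Markov operators, the binomial expansion gives
\begin{equation}
\label{eq:binomial}
\left\|(A-B)\left(\tfrac{A+B}{2}\right)^n\right\|_{\infty\to\infty}\leq 2^{-n}\sum_k\left|\binom{n}{k-1}-\binom nk\right|\xrightarrow[n\to\infty]{}0.
\end{equation}

\subsection{Buildings and Straight Lines}
\label{subsec:buildings}

Let $Y$ be an $\At$-complex of order $q$, finite or infinite. Let $X$ be its universal cover and $\Gamma$ the group of deck transformations. We use the following standard facts; see~\cite{CL01} for the first statement, \cite{CM94,Pa06} for the operators and spheres, and~\cite{AB08,BH99} for the geometry.

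\begin{enumerate}[label=(B\arabic*)]
\item \label{B:building} $X$ is an $\At$-building. In particular it is simplicial, and the metric $\rho$ that makes the triangles equilateral with side 1 is CAT(0).

\item \label{B:types} The vertices have types in $\mathbb Z/3$. The types split the neighbors of a vertex into two \defstyle{classes} of size $N$. Either class can be viewed as the points of the link, the other one being the lines. The operators $P_1$ and $P_2$ that average over the neighbors of relative type $+1$ and $-1$ commute, and $P=(P_1+P_2)/2$. A sphere of graph radius $k\geq 1$ has
$Nq^{2k-2}\big(2+(k-1)(1+1/q)\big)$
vertices.

\item \label{B:straight} An edge path $(x,z,z')$ is \defstyle{straight} if $x$ and $z'$ are in different classes of $\lk(z)$ and are not incident there. Then the directed edge $(z,z')$ is a \defstyle{successor} of $(x,z)$. Every directed edge has $q^2$ successors and $q^2$ predecessors. An edge path that is straight at each of its inner vertices is a geodesic. We speak of straight rays and straight lines.

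\item \label{B:boundary} The boundary $\partial X$ is a spherical building of type $A_2$. Its chambers have length $\pi/3$ for the angular metric $\angle$, and its vertices are the endpoints of the straight rays. If $p$ is such a vertex and $y$ is a vertex of $X$, the geodesic ray from $y$ to $p$ is a straight ray. We denote the vertex following $y$ on it by $s_p(y)$. The type of $p$ determines the class of $s_p(y)$ in $\lk(y)$, and the two types give the two classes. By convexity, $\rho(s_p(y),s_p(y'))\leq\rho(y,y')$.

\item \label{B:hyperbolic} Every nontrivial $\gamma\in\Gamma$ translates a geodesic line by some length $|\gamma|>0$, because it has no fixed point and is semisimple~\cite{Br99}. In particular, $\gamma^6$ is nontrivial. It preserves the types.
\end{enumerate}

The \defstyle{random line} through a directed edge $(x_0,x_1)$ is the straight line $(x_t)_{t\in\mathbb Z}$ obtained by repeatedly choosing uniform successors and, independently, uniform predecessors. Its \defstyle{backward end} $p$ is the endpoint of $(x_0,x_{-1},\ldots)$. So $s_p(x_t)=x_{t-1}$ for all $t$. Straightness is a local notion, so random lines are also defined in $Y$.

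Let $b_R$ be the number of vertices in a ball of graph radius $R$ in $X$. By~\ref{B:types}, it depends only on $q$ and $R$, and the sphere of radius $k$ has between $kq^{2k}$ and $\frac72kq^{2k}$ vertices. Hence, for $R\geq1$,
\begin{equation}
\label{eq:growth}
Rq^{2R}\leq b_R\leq 5Rq^{2R},\qquad \frac{b_{2R+1}}{b_R^2}\leq\frac{15q^2}{R}.
\end{equation}

\subsection{Unimodular Complexes}

The connected rooted triangle complexes of degree at most $D$ form a compact space, in which two complexes are close if they agree on a large ball around the root. A random element $(\bs Y,\bs y)$ is \defstyle{unimodular} if it satisfies the mass transport principle
\[
\mathbb E\sum_{z}g(\bs Y,\bs y,z)=\mathbb E\sum_z g(\bs Y,z,\bs y)
\]
for all Borel functions $g\geq0$ of doubly rooted complexes. Weak limits of uniformly rooted finite complexes are unimodular. Conditioning on an event that does not depend on the root preserves unimodularity. Also, a property that holds a.s.\ at the root holds a.s.\ at every vertex. See~\cite{AL07} for these facts.

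Assume that $\bs Y$ is an $\At$-complex a.s. Then the mass transport principle gives two stationarity properties:
\begin{enumerate}[label=(S\arabic*)]
\item \label{S:walk} Moving the root by one step of the simple random walk preserves the distribution of $(\bs Y,\bs y)$.
\item \label{S:line} Take the random line through a uniformly chosen edge leaving $\bs y$. The distribution of $\bs Y$ together with this line is invariant under shifting the time.
\end{enumerate}
Indeed, all vertices have $2N$ edge-ends, so the mass transport principle exchanges a uniform edge leaving the root with a uniform edge entering it. For~\ref{S:line}, note in addition that the successor chain is doubly stochastic by~\ref{B:straight}.

\section{Harmonic Functions along Straight Lines}
\label{sec:harmonic}

In this section, $Y$, $X$ and $\Gamma$ are as in Section~\ref{subsec:buildings} and are deterministic.

\begin{definition}
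\label{def:fork}
Let $(x_t)_{t\in\mathbb Z}$ be a straight line in $X$ with backward end $p$, and let $L\in\mathbb N$. A time $t$ is an \defstyle{$L$-fork} if there is a type-preserving $\gamma\in\Gamma$ such that
\[
\rho(x_t,\gamma x_t)\leq L\quad\text{and}\quad s_{\gamma p}(x_t)\neq x_{t-1}.
\]
The line is \defstyle{forking} if, for some $L$, infinitely many positive times are $L$-forks.
\end{definition}

These notions are $\Gamma$-invariant, so they depend only on the image of the line in $Y$. The aim of the section is:

\begin{proposition}
\label{prop:liouville}
If the random line through every directed edge is forking a.s., then $Y$ is Liouville.
\end{proposition}

Fix a bounded harmonic function on $Y$ and let $u$ be its lift to $X$. Since $u=P^nu$, \eqref{eq:binomial} gives $P_1u=P_2u=u$. That is, \emph{the sum of $u$ over either class of $\lk(z)$ equals $Nu(z)$}.

For an edge $\{x,z\}$, let $S(x,z)$ be the sum of $u(w)$ over the $q+1$ vertices $w$ that form a triangle with it. For a directed edge, define
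\[
M(x,z):=u(x)+q^3u(z)-qS(x,z).
\]
For an ordered triangle $(x,z,w)$, let $W(x,z,w)$ be the set of the $q$ vertices other than $x$ that form a triangle with $z$ and $w$. The edges $(w,y)$ with $y\in W(x,z,w)$ are parallel to $(x,z)$. We compare them with $(x,z)$ by
\[
\Delta(x,z,w):=M(x,z)-\frac1q\sum_{y\in W(x,z,w)}M(w,y).
\]
The functions $M$ and $\Delta$ are bounded and $\Gamma$-invariant.

\begin{lemma}
\label{lem:identities}
\begin{enumerate}[label=(\roman*)]
\item \label{id:mean} $M(e)$ is the average of $M$ over the successors of $e$.
\item \label{id:sum} For every directed edge $(x,z)$, one has $\sum_w\Delta(x,z,w)=0$.
\item \label{id:constant} If $\Delta$ vanishes on all ordered triangles, then $u$ is constant.
\end{enumerate}
\end{lemma}

\begin{proof}
\ref{id:mean}. View $x$ as a point of $\lk(z)$. The successors of $(x,z)$ correspond to the lines $z'$ that miss $x$, and every other point lies on $q$ of these lines. So
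\[
\sum_{z'}u(z')=Nu(z)-S(x,z),\qquad \sum_{z'}S(z,z')=q\big(Nu(z)-u(x)\big).
\]
As $1+(q-1)N=q^3$, it follows that $\sum_{z'}M(z,z')=q^2M(x,z)$.

\ref{id:sum}. View $z$ as a point of $\lk(w)$. Then $W(x,z,w)$ consists of the lines through $z$ other than $x$, and every point outside $x$ lies on exactly one of them. So
\[
\sum_{y}u(y)=S(w,z)-u(x),\qquad\sum_yS(w,y)=qu(z)+Nu(w)-S(x,w).
\]
Substituting these gives
\begin{equation}
\label{eq:Delta}
\begin{split}
\Delta(x,z,w)={}&(1+q^2)u(x)+(q^2+q)u(w)+(q^3+q)u(z)\\
&-q^2S(w,z)-qS(x,z)-S(x,w).
\end{split}
\end{equation}
Now sum over $w$. Counting in $\lk(z)$ and in $\lk(x)$ gives
\[
\sum_wS(w,z)=qu(x)+Nu(z),\qquad\sum_wS(x,w)=qu(z)+Nu(x).
\]
Also $\sum_wu(w)=S(x,z)$. All terms cancel.

\ref{id:constant}. Fix a triangle $\{x,w,z\}$. Let $a,b,c$ be the values of $u$ at $x,w,z$, and let $S_a,S_b,S_c$ be the values of $S$ on the respective opposite edges. By~\eqref{eq:Delta},
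\[
\Delta(x,z,w)-\Delta(x,w,z)=(q-1)\big((S_c+q^2c)-(S_b+q^2b)\big).
\]
By symmetry, the numbers $S_a+q^2a$, $S_b+q^2b$ and $S_c+q^2c$ have a common value $k$. Then~\eqref{eq:Delta} becomes
\[
0=\Delta(x,z,w)=N\big((q-1)^2a+q(a+b+c)-k\big).
\]
The same holds with $a$ replaced by $b$ or $c$ in the first term. Hence $a=b=c$, and $u$ is constant by connectivity.
\end{proof}

Let $(x_t)_t$ be a straight line and $(x_0,x_1,w_0)$ a triangle. In $\lk(x_{t+1})$, the edge to $x_t$ and the edge to $x_{t+2}$ are a non-incident point and line. Sending a line through $x_t$ to its intersection with $x_{t+2}$ is thus a bijection from the triangles on $(x_t,x_{t+1})$ to the triangles on $(x_{t+1},x_{t+2})$. So $w_0$ extends uniquely to a sequence $(w_t)_{t\in\mathbb Z}$ such that $(x_t,x_{t+1},w_t)$ is a triangle and $w_{t+1}\in W(x_t,x_{t+1},w_t)$. We call it the \defstyle{strip} of $w_0$.

\begin{lemma}
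\label{lem:strip}
\begin{enumerate}[label=(\roman*)]
\item \label{strip:successor} For every $y\in W(x_t,x_{t+1},w_t)$, the edge $(w_t,y)$ is a successor of $(w_{t-1},w_t)$. Moreover, $s_p(w_t)=w_{t-1}$, where $p$ is the backward end of $(x_t)_t$.
\item \label{strip:martingale} For the random line through $(x_0,x_1)$, the sequence $\Delta(x_t,x_{t+1},w_t)$, $t\geq0$, is a martingale.
\end{enumerate}
\end{lemma}

\begin{proof}
\ref{strip:successor}. In $\lk(w_t)$, view $x_t$ as a line. It contains the two distinct points $w_{t-1}$ and $x_{t+1}$. The vertex $y$ is another line through $x_{t+1}$, so it misses $w_{t-1}$. This is the first claim. In particular, $(w_t)_t$ is a straight line at bounded distance from $(x_t)_t$, which gives the second one.

\ref{strip:martingale}. Condition on the line up to $x_{t+1}$. By Lemma~\ref{lem:identities}\ref{id:mean}, the expectation of $M(x_{t+1},x_{t+2})$ is $M(x_t,x_{t+1})$. It remains to treat the second term of $\Delta$.

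Each $y\in W(x_t,x_{t+1},w_t)$ occurs as $w_{t+1}$ for exactly $q$ of the $q^2$ choices of $x_{t+2}$. Fix $y$, and view $x_{t+1}$ as a line of $\lk(y)$. The $q$ choices of $x_{t+2}$ are the points of this line other than $w_t$. For each of them, $W(x_{t+1},x_{t+2},y)$ is the set of the other lines through $x_{t+2}$. Altogether, each of the $q^2$ lines that miss $w_t$ appears exactly once. These are the successors of $(w_t,y)$. Hence, given $w_{t+1}=y$, the average of $M(y,y')$ over $y'\in W(x_{t+1},x_{t+2},y)$ has expectation $M(w_t,y)$. Averaging over $y$ completes the proof.
\end{proof}

For a directed edge $e$, let $\osc(e)$ be the maximum of $|M(e')-M(e)|$ over the successors $e'$ of $e$. For a vertex $p$ of $\partial X$, let
\[
e_p(y):=(s_p(y),y)
\]
be the edge that enters $y$ from the direction of $p$.

\begin{lemma}
\label{lem:flat}
Let $(x_t)_t$ be the random line through a given edge and let $p$ be its backward end. Almost surely, for every $K\in\mathbb N$,
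\[
\eta_K(t):=\max\{\osc(e_p(y)):\rho(y,x_t)\leq K\}\xrightarrow[t\to\infty]{}0.
\]
\end{lemma}

\begin{proof}
For a directed edge $f$, let $\mathcal D_t(f)$ be the set of the $q^{2t}$ edges reached from $f$ by $t$ successor steps. By Lemma~\ref{lem:identities}\ref{id:mean}, $M$ is a bounded martingale along the random ray from $f$. Its increments are orthogonal, and each successor has probability $q^{-2}$. So
\begin{equation}
\label{eq:energy}
\sum_{t\geq0}q^{-2t}\sum_{e\in\mathcal D_t(f)}\osc(e)^2\leq q^2\|M\|_\infty^2.
\end{equation}

Let $F$ be the finite set of directed edges that end within distance $K$ of $x_0$. If $\rho(y,x_t)\leq K$, then $\rho(s_p^t(y),x_0)\leq K$ by~\ref{B:boundary}. Therefore $e_p(y)\in\mathcal D_t(f)$ for $f=e_p(s_p^t(y))\in F$. Writing $e^+$ for the terminal vertex of $e$, we get
\[
\eta_K(t)^2\leq\sum_{f\in F}\ \sum_{e\in\mathcal D_t(f)}\osc(e)^2\,1_{\{\rho(e^+,x_t)\leq K\}}.
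\]
Geodesics are unique, so for $t\geq1$ the vertex $x_t$ is uniformly distributed on a set of $q^{2t-2}$ vertices. Hence the indicator has expectation at most $Cq^{-2t}$, where $C$ depends only on $q$ and $K$. By~\eqref{eq:energy}, $\sum_t\mathbb E[\eta_K(t)^2]<\infty$.
\end{proof}

The next lemma is where a deck transformation is used.

\begin{lemma}
\label{lem:fork}
If $t$ is an $L$-fork, then $|\Delta(x_{t-1},x_t,w)|\leq6q\,\eta_{L+1}(t)$ for every triangle $(x_{t-1},x_t,w)$.
\end{lemma}

\begin{proof}
Let $\gamma$ be as in Definition~\ref{def:fork}. Put $p':=\gamma p$, $y:=x_t$ and $\eta:=\eta_{L+1}(t)$. Let $z$ be $y$ or a neighbor of $y$. Then $\rho(\gamma^{-1}z,y)\leq L+1$ and $e_{p'}(z)=\gamma e_p(\gamma^{-1}z)$. By the $\Gamma$-invariance of $M$,
\[
\osc(e_p(z))\leq\eta\quad\text{and}\quad\osc(e_{p'}(z))\leq\eta.
\]
Since $\gamma$ preserves the types, $s_p(z)$ and $s_{p'}(z)$ are in the same class of $\lk(z)$. View them as points. At most $2q+1<N$ lines contain one of them, so $e_p(z)$ and $e_{p'}(z)$ have a common successor. Thus,
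\begin{equation}
\label{eq:common}
|M(e_p(z))-M(e_{p'}(z))|\leq2\eta.
\end{equation}

Now $a:=x_{t-1}$ and $a':=s_{p'}(y)$ are distinct points of $\lk(y)$. The vertices $w$ in the statement are the $q+1$ lines through $a$, and exactly one of them contains $a'$. Let $w$ be any of the other $q$. Then $(a',y,w)$ is straight. So $s_{p'}(w)=y$, and $e_{p'}(w)$ is a successor of $e_{p'}(y)$. Together with~\eqref{eq:common} for $z=y$ and $z=w$, this gives
\[
|M(e_p(y))-M(e_p(w))|\leq2\eta+\eta+2\eta.
\]
By Lemma~\ref{lem:strip}\ref{strip:successor}, applied to the strip through $w$, every edge $(w,y')$ with $y'\in W(a,y,w)$ is a successor of $e_p(w)$. Since $e_p(y)=(a,y)$, we obtain $|\Delta(a,y,w)|\leq6\eta$. The bound for the remaining $w$ follows from Lemma~\ref{lem:identities}\ref{id:sum}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:liouville}]
Fix an ordered triangle $(x_0,x_1,w_0)$. Consider the random line through $(x_0,x_1)$ and the strip of $w_0$. By Lemma~\ref{lem:strip}, $\Delta(x_t,x_{t+1},w_t)$ is a bounded martingale, so it converges a.s. By the assumption and Lemmas~\ref{lem:flat} and~\ref{lem:fork}, it a.s.\ tends to zero along a subsequence. Hence its limit is zero, and so is its initial value $\Delta(x_0,x_1,w_0)$. By Lemma~\ref{lem:identities}\ref{id:constant}, $u$ is constant.
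\end{proof}

\section{Infinite Unimodular Complexes Are Simply Connected}
\label{sec:limit}

\begin{theorem}
\label{thm:limit}
Let $(\bs Y,\bs y)$ be a unimodular random complex which is a.s.\ an infinite $\At$-complex of order $q$. Then $\bs Y$ is simply connected a.s.
\end{theorem}

We need two lemmas. The first one will produce forks.

\begin{lemma}
\label{lem:moved}
Let $\gamma\in\Gamma$ be nontrivial, and let $p$ be the endpoint of a ray obtained from a given directed edge of $X$ by choosing uniform successors. Then $\gamma p\neq p$ a.s.
\end{lemma}

\begin{proof}
We first show that $\angle(p,\zeta)\geq2\pi/3$ a.s., for any fixed $\zeta\in\partial X$. Let $(z_t)_{t\geq0}$ be the ray. The type of $p$ is determined by its first edge. A chamber containing $\zeta$ has a vertex $\ell$ of the other type, and $\angle(\zeta,\ell)\leq\pi/3$. At each time $t\geq1$, the vertices $s_\ell(z_t)$ and $z_{t+1}$ are in different classes of $\lk(z_t)$. At most $q+1$ of the $q^2$ choices of $z_{t+1}$ are incident to $s_\ell(z_t)$, and $q+1<q^2$. So a.s.\ the path $(s_\ell(z_t),z_t,z_{t+1})$ is straight for some $t$. Then $\ell$ and $p$ are the ends of a geodesic line. Hence $\angle(p,\ell)=\pi$, which proves the claim.

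Apply this to the two ends $\gamma^+$ and $\gamma^-$ of an axis of $\gamma$. Suppose that $\gamma p=p$, and let $\beta$ be a Busemann function of $p$. Then $\beta\circ\gamma-\beta$ is a constant $\tau$. The asymptotic slope of $\beta$ along a ray to $\zeta$ is $-\cos\angle(p,\zeta)$, as one sees in an apartment whose boundary contains $p$ and $\zeta$. Therefore,
\[
\tau=-|\gamma|\cos\angle(p,\gamma^+),\qquad-\tau=-|\gamma|\cos\angle(p,\gamma^-).
\]
Almost surely, both right hand sides are positive, which is impossible.
\end{proof}

\begin{lemma}
\label{lem:nonLiouville}
Under the assumptions of Theorem~\ref{thm:limit}, it is not the case that $\bs Y$ is Liouville a.s.
\end{lemma}

\begin{proof}
Let $Y$ be an infinite $\At$-complex. The random walk on a link has eigenvalues $\pm1$ and $\pm\lambda$, where $\lambda:=\sqrt q/(q+1)<1/2$, and the eigenvalue $1$ is simple. So every real function $g$ on a link satisfies
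\[
\mathrm{avg}_{i\sim j}\,g(i)g(j)\leq\lambda\,\mathrm{avg}(g^2)+(1-\lambda)(\mathrm{avg}\,g)^2.
\]
Given $f\in\ell^2(Y)$, apply this in each link to the values of $f$ at the far ends of the edges, and sum over the vertices. One gets
\[
\langle Pf,f\rangle\leq\lambda\|f\|^2+(1-\lambda)\|Pf\|^2.
\]
That is, $(I-P)(\lambda I-(1-\lambda)P)\geq0$. Thus the spectrum of $P$ lies in $[-1,\lambda/(1-\lambda)]\cup\{1\}$. If $1$ were in the spectrum, it would be an isolated point and hence an eigenvalue. This is impossible on an infinite connected graph. So the lazy walk $Q:=(I+P)/2$ has norm at most $\theta:=1/(2-2\lambda)<1$ on $\ell^2(Y)$.

Let $h_n$ be the expected Shannon entropy of $Q^n(\bs y,\cdot)$. All transition probabilities of $Q^n$ are at most $\theta^n$, so
\begin{equation}
\label{eq:entropy}
h_n\geq n\log(1/\theta).
\end{equation}
Let $\bs y'$ be obtained from $\bs y$ by one lazy step, and put $\mu_n:=Q^n(\bs y',\cdot)$ and $\nu_n:=Q^{n+1}(\bs y,\cdot)$. Then $\nu_n$ is the conditional mean of $\mu_n$ given $(\bs Y,\bs y)$, and $\mu_n\leq4N\nu_n$. By~\ref{S:walk} and the inequality $\log s\leq s-1$,
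\begin{equation}
\label{eq:increment}
h_{n+1}-h_n=\mathbb E\sum_z\mu_n(z)\log\frac{\mu_n(z)}{\nu_n(z)}\leq4N\,\mathbb E\|\mu_n-\nu_n\|_1.
\end{equation}

On a Liouville complex, $\|\mu_n-\nu_n\|_1\to0$. Otherwise, there are $c>0$ and functions $f_n$ with $|f_n|\leq1$ such that $Q^nf_n(\bs y')-Q^{n+1}f_n(\bs y)\geq c$ for infinitely many $n$. By~\eqref{eq:binomial} with $A=P$ and $B=I$, a pointwise subsequential limit of these functions $Q^nf_n$ is harmonic. It is bounded and takes different values at $\bs y'$ and $\bs y$, a contradiction.

So, if $\bs Y$ were Liouville a.s., then~\eqref{eq:increment} would give $h_{n+1}-h_n\to0$. This contradicts~\eqref{eq:entropy}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
Assume that the claim fails. By conditioning, we may assume that the deck group $\Gamma$ of $\bs Y$ is nontrivial a.s. Take the random line of~\ref{S:line}, lift it to a line $(x_t)_t$ in the universal cover, and let $p$ be its backward end.

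By~\ref{B:hyperbolic}, $\Gamma$ has a nontrivial type-preserving element. Since $\Gamma$ is countable, Lemma~\ref{lem:moved} shows that a.s.\ there is such an element $\gamma$ with $\gamma p\neq p$. Then $s_{\gamma p}(x_t)\neq x_{t-1}$ for some $t\leq0$, as otherwise the ray from $x_0$ to $\gamma p$ would be the ray to $p$. So a.s.\ some time is an $L$-fork for some $L$.

By~\ref{S:line} and the Poincar\'e recurrence theorem, for each $L$, almost every line that has an $L$-fork has infinitely many positive ones. Hence the line is forking a.s. This holds for each of the $2N$ edges leaving the root, and therefore, by unimodularity, for every directed edge of $\bs Y$. Proposition~\ref{prop:liouville} now shows that $\bs Y$ is Liouville a.s., contrary to Lemma~\ref{lem:nonLiouville}.
\end{proof}

\section{Proof of the Main Theorem}
\label{sec:proof}

We start with the version that allows defects.

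\begin{proof}[Proof of Theorem~\ref{thm:defects}]
Let $\mathcal Y(v,\delta)$ be the class of complexes counted in the theorem.

\vspace{2mm}
\textbf{Choosing the parameters}.
Put $\alpha:=\epsilon/3$. Choose $t>0$ and then $R\in\mathbb N$ such that
\begin{equation}
\label{eq:parameters}
De^{-t}\leq\alpha/3,\qquad15q^2t^2/R\leq\alpha/3,\qquad b_R\geq t.
\end{equation}
Call a vertex $y$ of a complex \defstyle{good} if $|B(y,R)|=b_R$ and $|B(z,2R+1)|\leq b_{2R+1}$ for all $z\in B(y,R)$.

\begin{lemma}
\label{lem:good}
There are $\delta>0$ and $v_1$ such that, for $v\geq v_1$, every $Y\in\mathcal Y(v,\delta)$ has at most $\alpha v/(3D)$ vertices that are not good.
\end{lemma}

We postpone the proof of this lemma, and fix $\delta$ and $Y\in\mathcal Y(v,\delta)$ as in its statement.

\vspace{2mm}
\textbf{Constructing a sparse graph}.
Declare each vertex of $Y$ a \defstyle{center} with probability $t/b_R$, independently. A vertex $y$ is \defstyle{covered} if it is good and $B(y,R)$ contains a center. For each covered $y$, choose a center $c(y)\in B(y,R)$. Let $H$ be the simple graph on the vertices of $Y$ with the following edges, loops being discarded:
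\begin{enumerate}[label=(\alph*)]
\item \label{edge:a} $\{y,c(y)\}$, for every covered $y$;
\item \label{edge:b} $\{c(y),c(y')\}$, for all covered $y$ and $y'$ that are adjacent in $Y$;
\item \label{edge:c} $\{y,y'\}$, for all $y$ and $y'$ that are adjacent in $Y$ and are not both covered.
\end{enumerate}
Vertices that are adjacent in $Y$ are at distance at most 3 in $H$. In particular, $H$ is connected. Conversely, vertices that are adjacent in $H$ are at distance at most $2R+1$ in $Y$. So the degrees of $H$ are at most $K:=D^{2R+2}$.

\vspace{2mm}
\textbf{The graph has few edges}.
There are at most $v$ edges of kind~\ref{edge:a}. An edge of kind~\ref{edge:b} joins two distinct centers at distance at most $2R+1$, each of which is within distance $R$ of a good vertex. There are at most $vb_{2R+1}$ candidates for such a pair. By~\eqref{eq:growth} and~\eqref{eq:parameters}, the expected number of these edges is at most
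\[
vb_{2R+1}(t/b_R)^2\leq\alpha v/3.
\]
A good vertex is uncovered with probability $(1-t/b_R)^{b_R}\leq e^{-t}$. By Lemma~\ref{lem:good} and~\eqref{eq:parameters}, the expected number of edges of kind~\ref{edge:c} is at most
\[
D\big(\alpha v/(3D)+e^{-t}v\big)\leq2\alpha v/3.
\]
Hence, for some choice of the centers, $H$ has at most $(1+\alpha)v$ edges.

\vspace{2mm}
\textbf{Encoding the complex}.
It remains to count the complexes that admit such a graph.

\begin{lemma}
\label{lem:encoding}
Consider the triangle complexes $Y$ with $v$ vertices and degree at most $D$ whose vertex set carries a connected graph $H$ with the following properties: its degrees are at most $K$, it has at most $(1+\alpha)v$ edges, and vertices adjacent in $Y$ are at distance at most 3 in $H$. There are at most $C^v(v^2+1)^{\alpha v+1}$ isomorphism classes of them, where $C$ depends only on $D$ and $K$.
\end{lemma}

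The proof is given below. Since $K$ does not depend on $v$ and $2\alpha<\epsilon$, this bound is at most $v^{\epsilon v}$ for large $v$. The theorem follows.
\end{proof}

We now supply the two postponed proofs.

\begin{proof}[Proof of Lemma~\ref{lem:good}]
If the lemma fails, there are $v_n\to\infty$, $\delta_n\to0$ and $Y_n\in\mathcal Y(v_n,\delta_n)$ such that the proportion of vertices of $Y_n$ that are not good exceeds $\alpha/(3D)$. Root $Y_n$ uniformly, and let $(\bs Y,\bs y)$ be a subsequential weak limit. It is unimodular. It is infinite a.s., since the $Y_n$ are connected. For each $r$, the probability that the $r$-ball around the root of $Y_n$ contains a non-projective vertex is at most $D^{r+1}\delta_n$, which tends to zero. So $\bs Y$ is an $\At$-complex of order $q$ a.s.

By Theorem~\ref{thm:limit} and~\ref{B:building}, $\bs Y$ is a building a.s. Hence $\bs y$ is good a.s. Being good depends only on a ball of fixed radius, so the proportion of good vertices in $Y_n$ tends to 1 along the subsequence. This is a contradiction.
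\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:encoding}]
Choose a spanning tree of $H$, a root, and an order on the children of each vertex. There are at most $4^v$ possibilities for the resulting plane tree. Label the vertices in depth-first order. At most $\alpha v+1$ edges of $H$ are outside the tree, and there are at most $(v^2+1)^{\alpha v+1}$ ways to list them. This determines $H$.

Next, number the edge-ends at each vertex $y$ of $Y$. For each of them, record the other endpoint of the edge, together with the number of the edge-end there. That endpoint is among the at most $4K^3$ vertices within distance 3 of $y$ in $H$. This determines the 1-skeleton of $Y$. Finally, record each triangle at one of its vertices, as a closed edge path of length three. Each vertex receives at most $D$ triangles, with at most $D^3$ possibilities for each. So, given $H$, the complex is determined by a choice at each vertex out of a number of options that depends only on $D$ and $K$.
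\end{proof}

The remaining statements of the introduction follow quickly.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\epsilon>0$, and apply Theorem~\ref{thm:defects} with $D=(q+1)N$. There are finitely many $\At$-complexes of order $q$ with fewer than $v_0$ vertices. Hence $a_q(v)\leq O(1)+v\cdot v^{\epsilon v}$. As $\epsilon$ is arbitrary, $\log a_q(v)=o(v\log v)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:subgroups}]
The quotient $Y_0$ of the building is a finite $\At$-complex of some order $q$. Let $m$ be the number of its vertices. Subgroups of index $n$ correspond to connected $n$-sheeted coverings $Y\to Y_0$ with a base vertex over a fixed vertex of $Y_0$. There are at most $a_q(mn)$ choices of $Y$ and $mn$ choices of the base vertex. The covering map is determined by its restrictions to the $O(n)$ cells of $Y$, and each restriction has a bounded number of possibilities. So the number of subgroups is at most $e^{O(n)}a_q(mn)=n^{o(n)}$.
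\end{proof}

\begin{thebibliography}{BGLM02}

\bibitem[AB08]{AB08} P.~Abramenko and K.~S.~Brown. \emph{Buildings: Theory and Applications}. Springer, 2008.

\bibitem[ABB+17]{ABB17} M.~Ab\'ert, N.~Bergeron, I.~Biringer, T.~Gelander, N.~Nikolov, J.~Raimbault and I.~Samet. On the growth of $L^2$-invariants for sequences of lattices in Lie groups. \emph{Ann. of Math.} 185, 2017.

\bibitem[AL07]{AL07} D.~Aldous and R.~Lyons. Processes on unimodular random networks. \emph{Electron. J. Probab.} 12, 2007.

\bibitem[BB25]{BB25} E.~Bevilacqua and L.~Bowen. Metric criteria for fixed price of countable groups. arXiv:2510.05459.

\bibitem[BC12]{BC12} I.~Benjamini and N.~Curien. Ergodic theory on stationary random graphs. \emph{Electron. J. Probab.} 17, 2012.

\bibitem[BCL19]{BCL19} U.~Bader, P.-E.~Caprace and J.~L\'ecureux. On the linearity of lattices in affine buildings and ergodicity of the singular Cartan flow. \emph{J. Amer. Math. Soc.} 32, 2019.

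\bibitem[BFL23]{BFL23} U.~Bader, A.~Furman and J.~L\'ecureux. Normal subgroup theorem for groups acting on $\At$-buildings. Preprint, 2023.

\bibitem[BGLM02]{BGLM02} M.~Burger, T.~Gelander, A.~Lubotzky and S.~Mozes. Counting hyperbolic manifolds. \emph{Geom. Funct. Anal.} 12, 2002.

\bibitem[BH99]{BH99} M.~R.~Bridson and A.~Haefliger. \emph{Metric Spaces of Non-Positive Curvature}. Springer, 1999.

\bibitem[BL12]{BL12} M.~Belolipetsky and A.~Lubotzky. Manifolds counting and class field towers. \emph{Adv. Math.} 229, 2012.

\bibitem[Bol82]{Bo82} B.~Bollob\'as. The asymptotic number of unlabelled regular graphs. \emph{J. London Math. Soc.} 26, 1982.

\bibitem[Bri99]{Br99} M.~R.~Bridson. On the semisimplicity of polyhedral isometries. \emph{Proc. Amer. Math. Soc.} 127, 1999.

\bibitem[CL01]{CL01} R.~Charney and A.~Lytchak. Metric characterizations of spherical and Euclidean buildings. \emph{Geom. Topol.} 5, 2001.

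\bibitem[CM94]{CM94} D.~I.~Cartwright and W.~M{\l}otkowski. Harmonic analysis for groups acting on triangle buildings. \emph{J. Austral. Math. Soc. Ser. A} 56, 1994.

\bibitem[CMSZ93]{CMSZ93} D.~I.~Cartwright, A.~M.~Mantero, T.~Steger and A.~Zappa. Groups acting simply transitively on the vertices of a building of type $\At$, I and II. \emph{Geom. Dedicata} 47, 1993.

\bibitem[Ele07]{El07} G.~Elek. The combinatorial cost. \emph{Enseign. Math.} 53, 2007.

\bibitem[FMW23]{FMW} M.~Fr\k{a}czyk, S.~Mellick and A.~Wilkens. Poisson--Voronoi tessellations and fixed price in higher rank. arXiv:2307.01194.

\bibitem[Gar73]{Ga73} H.~Garland. $p$-adic curvature and the cohomology of discrete subgroups of $p$-adic groups. \emph{Ann. of Math.} 97, 1973.

\bibitem[GL18]{GL18} T.~Gelander and A.~Levit. Invariant random subgroups over non-Archimedean local fields. \emph{Math. Ann.} 372, 2018.

\bibitem[Khe25]{Kh25} A.~Khezeli. Products of infinite countable groups have fixed price one. arXiv:2509.08325.

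\bibitem[KV83]{KV83} V.~A.~Kaimanovich and A.~M.~Vershik. Random walks on discrete groups: boundary and entropy. \emph{Ann. Probab.} 11, 1983.

\bibitem[LSV05]{LSV05} A.~Lubotzky, B.~Samuels and U.~Vishne. Ramanujan complexes of type $\tilde A_d$. \emph{Israel J. Math.} 149, 2005.

\bibitem[Lub18]{Lu18} A.~Lubotzky. High dimensional expanders. \emph{Proceedings of the ICM}, 2018.

\bibitem[Mar91]{Ma91} G.~A.~Margulis. \emph{Discrete Subgroups of Semisimple Lie Groups}. Springer, 1991.

\bibitem[Opp18]{Op18} I.~Oppenheim. Local spectral expansion approach to high dimensional expanders, Part I: Descent of spectral gaps. \emph{Discrete Comput. Geom.} 59, 2018.

\bibitem[Par06]{Pa06} J.~Parkinson. Buildings and Hecke algebras. \emph{J. Algebra} 297, 2006.

\bibitem[Rad17]{Ra17} N.~Radu. A lattice in a residually non-Desarguesian $\At$-building. \emph{Bull. Lond. Math. Soc.} 49, 2017.

\bibitem[Ron86]{Ro86} M.~A.~Ronan. A construction of buildings with no rank 3 residues of spherical type. In \emph{Buildings and the Geometry of Diagrams}, Lecture Notes in Math. 1181, Springer, 1986.

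\bibitem[Slu26a]{Sl26a} R.~Slutsky. A product-neighbourhood criterion for fixed price one. arXiv:2607.20273.

\bibitem[Slu26b]{Sl26b} R.~Slutsky. Sparse random covers and growth of torsion in first homology. arXiv:2608.05037.

\bibitem[SZ94]{SZ94} G.~Stuck and R.~J.~Zimmer. Stabilizers for ergodic actions of higher rank semisimple groups. \emph{Ann. of Math.} 139, 1994.

\end{thebibliography}

\end{document}
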